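\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\define}[1]{\textbf{#1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
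\newtheorem{ex}[thm]{Example}

\title{Minimal Models of Invariant Subvarieties of Translation Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

By theorems of Eskin, Mirzakhani, Mohammadi and Filip \cite{EM,EMM,FilipSplit}, the closure of a $\GL^+(2,\R)$-orbit in a stratum of translation surfaces is an algebraic variety defined by real linear equations in period coordinates. We call these closures \define{invariant subvarieties}, and we allow marked points. This paper is about the ways in which two of them can be coupled under the diagonal action on a product of strata.

\begin{defn}
Let $\Delta$ be a closed, irreducible, invariant algebraic subvariety of a product of two strata, defined by real linear equations in period coordinates. It is \define{prime} if it is not a product. If $\Delta$ is prime and its projections have closures $\cM_1$ and $\cM_2$, then $\Delta$ is a \define{quasidiagonal} in $\cM_1\times\cM_2$, and $\cM_1,\cM_2$ are \define{related}.
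\end{defn}

The ratio of the two areas is constant on a prime subvariety \cite[Corollary 7.4]{CW}, and we always normalize it to be $1$. Being related is an equivalence relation \cite{Zhang}.

Zhang \cite{Zhang} showed that the diagonal and the antidiagonal are the only quasidiagonals when both factors are strata or hyperelliptic loci in genus at least $2$ without marked points. He raised the problem of classifying the equivalence classes. He also asked whether every class of rank at least $2$ has a minimal element, from which the others are obtained by marking points and taking branched covers.

We show that every class except that of the torus has a minimal element as a $\GL^+(2,\R)$-space, and that this space controls all quasidiagonals, joinings and factors. There is no hypothesis on rank or genus.

\begin{defn}
Let $T\cM\subset H^1(X,\Sigma;\R)$ be the real subspace whose complexification is the local model of $\cM$, and let $p$ be the map to absolute cohomology. Let $W$ be the smallest subspace defined over $\Q$ that contains $H=p(T\cM)$. It corresponds to a factor of the Jacobian. We call $\cM$ \define{toral} if $\dim W=2$, that is, if $\cM$ consists of torus covers, and \define{nontoral} otherwise.

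The space of Rel directions is $R=T\cM\cap\ker p$. Let $R_0=R_0(\cM)$ consist of those $v\in R$ for which the Hodge structure on $W$ has derivative zero in the direction $v$ at every point of $\cM$. The \define{leaves of $R_0$} are the leaves of the foliation tangent to $R_0\otimes\C$.
\end{defn}

For instance, moving a marked point, or moving a branch point over a fixed surface, is a direction in $R_0$. Write $G=\SL(2,\R)$, write $P$ for its upper triangular subgroup, and write $\mu_\cM$ for the affine probability measure on the unit area locus of $\cM$. Our main theorem is the following.

\begin{thm}\label{main}
Let $\cR$ be an equivalence class of nontoral invariant subvarieties. There is a connected complex orbifold $\cM_\cR$, with real linear period charts and a $\GL^+(2,\R)$-action, and for each $\cM\in\cR$ there is an equivariant map $\pi_\cM:\cM\to\cM_\cR$ with open dense image, such that the following hold.
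\begin{enumerate}
\item In charts, $\pi_\cM$ is the complexification of the quotient map $T\cM\to T\cM/R_0$. Each fiber is a finite union of leaves of $R_0$, and each leaf is a closed algebraic subvariety.
\item For $\cM_1,\cM_2\in\cR$, the fiber product $\cM_1\times_{\cM_\cR}\cM_2$ is a finite union of quasidiagonals. It contains every quasidiagonal in $\cM_1\times\cM_2$.
\item The map $\pi_\cM$ is measurable with respect to every nontrivial $P$-invariant sub-$\sigma$-algebra of $(\cM,\mu_\cM)$. The only ergodic self-joinings of $\cM_\cR$, for $G$ or for $P$, are the product and the diagonal.
\end{enumerate}
\end{thm}

We call $\cM_\cR$ the \define{minimal model} of the class. By (3), it is the unique smallest nontrivial factor of each member.

\begin{ex}
For a component $\cH$ of a stratum in genus at least $2$, Zhang's theorem says that $\cH/\pm1$ is open and dense in the minimal model. For a nonarithmetic Teichm\"uller curve, the minimal model is the quotient of $\GL^+(2,\R)$ by the commensurator of the Veech group. In that case (2) is Margulis's theorem that the commensurator is discrete \cite{Margulis}, and (3) is the counterpart of Ratner's theorem on joinings \cite{Ratner}. Theorem \ref{main} extends this picture to all nontoral invariant subvarieties.

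The toral subvarieties form a single class, since each one maps to the space of tori through its lattice of absolute periods. The theorem fails for that class because of the Hecke correspondences.
\end{ex}

Related subvarieties have the same $\dim W$ (Corollary \ref{same-spec}), so it makes sense to call a prime subvariety nontoral. The finiteness in (2) persists when the two factors are allowed to vary.

\begin{thm}\label{finite}
A product of two strata contains finitely many nontoral prime subvarieties $\Delta_1,\dots,\Delta_n$ such that every nontoral prime subvariety lies in some $\Delta_j$.
\end{thm}

Both theorems use the classification of measures and orbit closures on products of strata due to Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFRH}. That classification produces linear submanifolds, whereas quasidiagonals are algebraic by definition. We close this gap.

\begin{thm}\label{algebraic}
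The closure of the $\GL^+(2,\R)$-orbit of a pair of unit area surfaces is either a prime algebraic subvariety or the equal area locus in a product of two invariant subvarieties.
\end{thm}

Thus two affine measures are disjoint unless their supports are related. In the nontoral case, the rank, the field of definition and $\dim R-\dim R_0$ depend only on the class (Lemmas \ref{graph} and \ref{branches}). They are therefore invariants of the measurable $G$-action.

Our first application is to the Rel foliation. Its ergodicity has been studied for strata by McMullen \cite{McMullen}, Calsamiglia--Deroin--Francaviglia \cite{CDF}, Hamenst\"adt \cite{Ham} and Winsor \cite{Winsor}, and Ygouf \cite{Ygouf} gave a criterion for density of leaves in rank one. Chaika and Weiss \cite{ChaikaWeiss} proved mixing of real Rel flows on strata and on some other invariant subvarieties. We obtain a necessary and sufficient condition in every nontoral invariant subvariety. The passage from joinings to Rel in the proof is due to Chaika and Weiss.

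\begin{cor}\label{rel}
Let $\cM$ be nontoral and let $v\in R$. If $v\notin R_0$, the real Rel flow $X\mapsto X+tv$ is mixing for $\mu_\cM$. If $v\in R_0$, it is not ergodic. Consequently, in any invariant subvariety, either every Rel leaf is a closed algebraic subvariety or the Rel foliation is ergodic on the unit area locus.
\end{cor}

\begin{proof}
The flow is defined for all time on surfaces without horizontal saddle connections \cite{MinskyWeiss}. It preserves $\mu_\cM$ and is normalized by $P$, so its invariant sets form a $P$-invariant $\sigma$-algebra. If this $\sigma$-algebra is nontrivial, then $\pi_\cM$ is constant along the flow by Theorem \ref{main}(3), and so $v\in R_0$ by (1). Conversely, if $v\in R_0$ then $\pi_\cM$ is a nonconstant invariant map.

Suppose the flow is ergodic. Its maximal spectral type on functions of mean zero has no atom at $0$. It is quasi-invariant under positive dilations, because diagonal matrices rescale time. Hence it is absolutely continuous, and the flow is mixing.

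If $R\ne R_0$, the Rel foliation is therefore ergodic. If $R=R_0$, its leaves are closed subvarieties by (1). In the toral case the leaves are the components of the fibers of the map to the space of tori.
\end{proof}

If $W$ is all of $H^1(X;\R)$ and there are no marked points, the Torelli theorem gives $R_0=0$, so every nonzero real Rel flow is mixing. This includes strata and the nonarithmetic eigenform loci in genus $2$.

The second application is to Veech groups.

\begin{cor}
With finitely many exceptions, the Veech group of a nonarithmetic Teichm\"uller curve in $\cH(2)$ is its own commensurator in $\SL(2,\R)$, and no conjugate of it is commensurable with the Veech group of another Teichm\"uller curve in $\cH(2)$.
\end{cor}

\begin{proof}
Let $X_1,X_2\in\cH(2)$ be unit area Veech surfaces with commensurable nonarithmetic Veech groups. The $\GL^+(2,\R)$-orbit of $(X_1,X_2)$ is closed, and it is a nontoral prime subvariety by Theorem \ref{algebraic}. By Theorem \ref{finite}, all but finitely many such orbits lie in strictly larger prime subvarieties. Since $\cH(2)$ has no Rel, Lemma \ref{graph} shows that a larger one has rank $2$, so it is a quasidiagonal in $\cH(2)\times\cH(2)$. By \cite{Zhang} it is the diagonal, and $X_1=X_2$. Both assertions follow on replacing $X_1$ by $gX_1$ with $g\in G$.
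\end{proof}

\begin{rmk}
Theorem \ref{main} is a statement about moduli spaces. We do not prove that $\cM_\cR$ is an invariant subvariety of a stratum, or that the maps $\pi_\cM$ come from coverings of surfaces. So we do not answer Zhang's question in its literal form. In particular, we leave the following open.
\end{rmk}

\begin{question}
Is $R_0$ always generated by motions of marked points, and of branch points over a fixed quotient surface?
\end{question}

The proofs do not use degeneration or induction. They rest on one continuous invariant, the list of singular values of the second fundamental form of the Hodge bundle along Teichm\"uller disks. This list agrees on the two sides of a quasidiagonal and is never constant in the nontoral case. Obstructing equidistribution by a closed Hodge-theoretic condition is an idea of Matheus--Wright \cite{MatheusWright} and Eskin--Filip--Wright \cite{EFW}. The proof of Theorem \ref{algebraic} follows Filip's method for a single stratum \cite{FilipSemi,FilipSplit}. Baron \cite{Baron} has extended Filip's semisimplicity results to products of strata, and her work overlaps with Proposition \ref{hodge}(1). For subvarieties already known to be algebraic, Chen and Wright \cite[Theorem 1.3]{CW} showed that absolute periods determine each other and that the Jacobians have isogenous factors.

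\medskip
\noindent\textbf{Organization:} Section 2 collects the results we quote and proves the basic facts about the invariant. Section 3 proves Theorem \ref{algebraic}. Section 4 proves Theorems \ref{finite} and \ref{main}. Section 5 is an appendix containing an integrability estimate.

\section{Background}

We replace each stratum by a finite cover that is a manifold and on which the set $\Sigma$ of zeros and marked points is labeled. Nothing is lost, since graphs of deck transformations are quasidiagonals. The local system $\ker p$ is then trivial.

An invariant subvariety may have self-intersections. We use the same letter for its normalization, which is a connected smooth variety with a proper, generically injective immersion into the stratum. The map $\pi_\cM$ is defined on the normalization. A subvariety of $\cM_1\times\cM_2$ that dominates both factors is identified with its lift to the normalizations. A superscript $1$ denotes a unit area locus.

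\subsection{Invariant Subvarieties}

Every ergodic $G$-invariant probability measure on the unit area locus of a stratum is some $\mu_\cM$. Every closed $\GL^+(2,\R)$-invariant subset is a finite union of invariant subvarieties \cite{EM,EMM,FilipSplit}. We also need the following.

\begin{thm}[Wright \cite{Wright}, Filip \cite{FilipSemi,FilipSplit,FilipZero}]\label{structure}
The subspaces $T\cM$ and $H$ have the same field of definition $k$, which is a totally real number field. We have $W=\bigoplus_{\sigma:k\to\R}H^\sigma$, where the $H^\sigma$ are the Galois conjugates of $H$. Each $H^\sigma$ is a polarized variation of Hodge structure on $\cM$. Its monodromy is Zariski dense in the symplectic group, and it has no zero Lyapunov exponents.
\end{thm}

In particular each $H^\sigma$ is absolutely irreducible on every finite cover of $\cM$. The exponent $1$ is simple on $H^1(X;\R)$ \cite{Forni} and occurs in $H$. So $H$ is not isomorphic to any other $H^\sigma$ on any finite cover.

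\subsection{Products of Strata}

\begin{defn}
A \define{linear correspondence} is a connected complex manifold $\Delta$ with a proper, generically injective, $\GL^+(2,\R)$-equivariant immersion into a product of two strata, such that:
\begin{enumerate}
\item locally $\Delta$ is an open subset of $T\Delta\otimes\C$ in period coordinates, for a real subspace $T\Delta$;
\item the two components have equal area;
\item $\Delta^1$ carries an ergodic $G$-invariant probability measure $\nu_\Delta$ in the Lebesgue class.
\end{enumerate}
\end{defn}

\begin{thm}[Brown--Eskin--Filip--Rodriguez Hertz \cite{BEFRH}]\label{wand}
Let $\cH_1,\cH_2$ be strata. Every ergodic $P$-invariant probability measure on $\cH_1^1\times\cH_2^1$ is either a product $\mu_{\cN_1}\times\mu_{\cN_2}$ or the measure $\nu_\Delta$ of a linear correspondence. Every closed $G$-invariant subset is a finite union of supports of such measures.
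\end{thm}

This is the two-component case of their extension of the theorems of \cite{EM} and \cite[Section 2]{EMM}. An affine measure comes from a linear manifold that either is stable under scaling the two components separately, or has components of equal area. In the first case its tangent space contains $(\omega_1,0)$ at every point, so it is a product.

Every prime subvariety is a linear correspondence \cite[Corollary 7.4]{CW}. In view of Theorem \ref{wand}, Theorem \ref{algebraic} is the converse statement.

\subsection{The Second Fundamental Form}

For a surface $(X,\omega)$ of genus $g$, define a symmetric form on holomorphic $1$-forms by
\[
B(\alpha,\beta)=\frac i2\int_X\alpha\beta\,\frac{\overline\omega}{\omega}.
\]
We recall its properties from \cite{Forni,FMZ}. Its singular values for the Hodge norm satisfy $1=s_1>s_2\ge\dots\ge s_g\ge0$, and $s_1$ comes from $\omega$. They are unchanged when $\omega$ is scaled.

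Let $\tau(z)$ be the period matrix of the surface with periods $\re\omega+z\im\omega$, for $z$ in the upper half plane. By Rauch's formula, the singular values of $B$ at that surface are those of
\begin{equation}\label{rauch}
(\im z)\,(\im\tau)^{-1/2}\,\tau'(z)\,(\im\tau)^{-1/2}.
\end{equation}
Thus $B$ splits along subvariations of Hodge structure. Its singular values on a subvariation depend only on the restriction of that subvariation to the Teichm\"uller disk, and the characteristic polynomial of $B^*B$ is real analytic. If $B$ vanishes identically on a $G$-invariant Hodge subbundle, then $G$ preserves the Hodge norm on that subbundle.

\begin{defn}
For $X\in\cM$, let $\Spec(X)$ be the list, with multiplicity, of singular values of $B$ on the orthogonal complement of $\omega$ in $W^{1,0}$.
\end{defn}

This is a continuous function on $\cM$. Its entries lie in $[0,1)$, and it is empty exactly when $\cM$ is toral.

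\begin{lemma}\label{no-constant}
Let $\cM$ be an invariant subvariety and let $0<s<1$. The surfaces for which $s$ is not a singular value of $B$ form an open dense subset of $\cM$.
\end{lemma}

\begin{proof}
Since $\det(B^*B-s^2)$ is real analytic, it suffices to find one such surface. By \cite{SmillieWeiss}, $\cM$ contains a horizontally periodic surface $(X,\omega)$. Let $m_j$ be the moduli of its horizontal cylinders. Replacing each cylinder by two half-infinite cylinders gives a nodal curve. The surface with periods $\re\omega+z\im\omega$ is obtained from this fixed curve by plumbing, with parameters that are constant multiples of $e^{2\pi i m_jz}$.

Choose a symplectic basis in which the core curves lie in the span of the $A$-cycles. The standard expansion of the period matrix in plumbing parameters \cite[Chapter III]{Fay} gives
\[
\tau(z)=zQ+\tau_0+O(e^{-c\im z}),\qquad \tau'(z)=Q+O(e^{-c\im z}).
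\]
Here $c>0$, the matrix $Q$ is real and positive semidefinite, and $\im\tau_0$ is positive definite on $\ker Q$.

Put $z=iy$ and let $y\to\infty$. Then $(\im\tau)^{-1}$ stays bounded, so \eqref{rauch} differs by $o(1)$ from
\[
(yQ+\im\tau_0)^{-1/2}\,yQ\,(yQ+\im\tau_0)^{-1/2}.
\]
Every eigenvalue of this symmetric matrix tends to $0$ or $1$. So $s$ is not a singular value when $y$ is large.
\end{proof}

\begin{lemma}\label{nonconstant}
If $\cM$ is nontoral, then $\Spec$ is not constant, and it does not vanish identically on any nonempty open set.
\end{lemma}

\begin{proof}
If $\Spec$ is constant, then it is zero by Lemma \ref{no-constant}. If it is zero on an open set, then it is zero everywhere by analyticity. In either case $G$ preserves the Hodge norm on the complement of $\langle\re\omega,\im\omega\rangle$ in $W$. This complement is nonzero, so $W$ has a zero Lyapunov exponent, contrary to Theorem \ref{structure}.
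\end{proof}

\subsection{A Liouville Lemma}

Let $V$ be a real polarized variation of Hodge structure. We write $V^{\mathrm{low}}$ for its nonzero piece $V^{a,b}$ with the smallest $a$. It is a holomorphic quotient of $V_\C$ and also a smooth subbundle of it. If $\psi$ is a holomorphic section of $V^{\mathrm{low}}$ and $D$ is the flat connection, Griffiths's curvature formula gives
\begin{equation}\label{bochner}
\partial_z\partial_{\bar z}\|\psi\|^2=\|D_z\psi\|^2+\|D_{\bar z}\psi\|^2
\end{equation}
along any holomorphic curve; see \cite[Section 7]{Schmid}. The next lemma is the form in which we use Filip's subharmonicity argument.

\begin{lemma}\label{liouville}
Let $V$ be a real polarized variation of Hodge structure on a linear correspondence $\Delta$, and let $\psi$ be a holomorphic section of $V^{\mathrm{low}}$. Put $u=\log(1+\|\psi\|^2)$. Suppose $u$ is invariant under scaling by $\C^*$, and that $\sup_{g\in K}|u(gx)-u(x)|$ is $\nu_\Delta$-integrable for every compact $K\subset G$. Then $\psi$ is a flat section of $V_\C$.
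\end{lemma}

\begin{proof}
Since $\psi$ is holomorphic, $\bigl|\partial_z\|\psi\|^2\bigr|\le\|\psi\|\,\|D_z\psi\|$. Together with \eqref{bochner}, this gives
\[
\partial_z\partial_{\bar z}u\ \ge\ \frac{\|D_z\psi\|^2+\|D_{\bar z}\psi\|^2}{(1+\|\psi\|^2)^2}.
\]
So $u$ is subharmonic on Teichm\"uller disks. Let $g_t$ be the diagonal flow and $r_\theta$ the rotations. Then
\[
\frac1{2\pi}\int_0^{2\pi}\bigl(u(g_tr_\theta x)-u(x)\bigr)\,d\theta\ \ge\ 0 .
\]
The integral of the left side against $\nu_\Delta$ is zero. Indeed, for each $g$ the integrable function $u\circ g-u$ has mean zero, as one sees by truncating $u$ and using dominated convergence.

Hence $u$ is harmonic on almost every disk. By the first inequality, $\psi$ is flat along those disks and $\|\psi\|$ is constant on them. By ergodicity, continuity and scale invariance, $\|\psi\|$ is constant on $\Delta$. Now \eqref{bochner}, applied to all holomorphic curves, gives $D\psi=0$.
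\end{proof}

\section{Algebraicity}

Throughout this section $\Delta$ is a linear correspondence and $\cM_1,\cM_2$ are the closures of its projections. The objects attached to $\cM_i$ carry the subscript $i$.

\begin{lemma}\label{finite-index}
Each projection $\Delta\to\cM_i$ is a submersion, and the image of $\pi_1(\Delta)$ in $\pi_1(\cM_i)$ has finite index.
\end{lemma}

\begin{proof}
The image of $\nu_\Delta$ is ergodic with support $\cM_i^1$, so it is $\mu_{\cM_i}$. The projection is linear in charts and its image has positive measure, so it is a submersion.

Let $\widetilde\cM\to\cM_i$ be the connected cover corresponding to the image of $\pi_1(\Delta)$, and let $U\subset\widetilde\cM$ be the image of $\Delta$. The set $U$ is open and invariant under the lifted action. The image of $\nu_\Delta$ on $U^1$ is ergodic and in the Lebesgue class. It is therefore a constant multiple of the lift of $\mu_{\cM_i}$, and $U^1$ has finite volume.

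Let $n(X)$ be the number of points of $U$ over $X$. This function is invariant and integrable, so it equals a finite constant $n$ almost everywhere. It is lower semicontinuous. Hence $n(X)\le n$ everywhere, and the set $\cM^\circ=\{n(X)=n\}$ is open. Over $\cM^\circ$ the set $U$ is an $n$-sheeted cover, so it is open and closed in the preimage of $\cM^\circ$ in $\widetilde\cM$.

The complement of $\cM^\circ$ is closed, invariant and null, so it lies in a proper subvariety. Therefore the preimage of $\cM^\circ$ is connected. It follows that $\widetilde\cM\to\cM_i$ has degree $n$.
\end{proof}

Thus the local systems $H_i^\sigma$ stay absolutely irreducible on $\Delta$, and $H_i$ is not isomorphic there to any of its other conjugates.

\begin{lemma}\label{graph}
The subspace $p(T\Delta)$ is the graph of a flat isomorphism $\phi:H_1\to H_2$. The fields $k_1$ and $k_2$ are the same field $k$. After the second component is multiplied by a suitable positive constant, $T\Delta$ and $\phi$ are defined over $k$.
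\end{lemma}

\begin{proof}
The flat subspace $p(T\Delta)\subset H_1\oplus H_2$ surjects onto both summands. By irreducibility it is either the graph of an isomorphism or everything. In the second case the two areas would vary independently, which is false.

An automorphism $\rho$ of $\C$ fixes $k_i$ pointwise if and only if $H_i^\rho=H_i$, and this holds if and only if $H_i^\rho\cong H_i$ on $\Delta$. Since $H_1\cong H_2$, we get $k_1=k_2$. By Schur's lemma the space of flat maps $H_1\to H_2$ is a line, and it is defined over $k$. So we can rescale to make $\phi$ defined over $k$.

Let $\widehat H=p^{-1}(\graph\phi)$, the preimage being taken in the relative cohomology of $X_1\sqcup X_2$. Let $\rho\in\Aut(\C/k)$ and let $T'$ be the conjugate of $T\Delta\otimes\C$ by $\rho$. Then $T'$ is a flat subspace of $\widehat H_\C$ that surjects onto the graph. So $\widehat H_\C/T'$ is a quotient of $\ker p\otimes\C$, and it is a trivial local system.

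The class of $(\re\omega_1,\re\omega_2)$ in this quotient is a continuous function on $\Delta$, and $g_t$ multiplies it by $e^t$. By Poincar\'e recurrence it vanishes. These real parts fill an open subset of $T\Delta$, so $T\Delta\otimes\C\subset T'$. The dimensions agree, so equality holds. As $\rho$ was arbitrary, $T\Delta$ is defined over $k$.
\end{proof}

For the rest of the section we use this rescaling. It affects neither the underlying Riemann surfaces nor algebraicity. For each embedding $\sigma:k\to\R$ we have a flat isomorphism $\phi^\sigma:H_1^\sigma\to H_2^\sigma$ and a flat subspace $T\Delta^\sigma$ that surjects onto its graph.

\begin{prop}\label{hodge}
For each $\sigma$ the following hold at every point of $\Delta$.
\begin{enumerate}
\item The map $\phi^\sigma$ takes holomorphic forms to holomorphic forms.
\item For every holomorphic form $\alpha$ in $H_1^\sigma\otimes\C$, the relative cohomology class of $(\alpha,\phi^\sigma\alpha)$ lies in $T\Delta^\sigma\otimes\C$.
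\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $V=\Hom(H_1^\sigma,H_2^\sigma)$, and let $\psi$ be the component of $\phi^\sigma$ that maps $(1,0)$-classes to $(0,1)$-classes. It is the image of a flat section in $V^{\mathrm{low}}$, so it is holomorphic. Let $\phi^{0,0}$ be the component that preserves types. Since $\phi^\sigma$ is real,
\[
\|\phi^\sigma\|^2=\|\phi^{0,0}\|^2+2\|\psi\|^2 .
\]
The polarization of $V$ is flat, so $\|\phi^{0,0}\|^2-2\|\psi\|^2$ is constant. This constant is nonzero, because irreducibility forces $\phi^\sigma$ to multiply the symplectic form by a nonzero number. Hence $1+\|\psi\|^2$ and $\|\phi^\sigma\|^2$ agree up to a bounded factor.

As $\phi^\sigma$ is flat, Lemma \ref{integrable} shows that the hypothesis of Lemma \ref{liouville} holds. So $\psi$ is a flat homomorphism. It kills the $(0,1)$-classes, so it is zero by irreducibility. This proves (1). It also follows that $\phi^\sigma$ multiplies the Hodge norm by a constant.

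(2) Let $\widehat H^\sigma=p^{-1}(\graph\phi^\sigma)$, and let $\ell$ be a nonzero real functional on $\widehat H^\sigma$ that vanishes on $T\Delta^\sigma$. The quotient $\widehat H^\sigma/T\Delta^\sigma$ is a trivial local system, so $\ell$ extends to a global flat functional. Its restriction to $\ker p$ is constant and nonzero.

For holomorphic $\alpha$, set $\psi(\alpha)=\ell[(\alpha,\phi^\sigma\alpha)]$. Relative periods of holomorphic forms vary holomorphically. So $\psi$ is a holomorphic section of $V^{\mathrm{low}}$, where now $V$ is the dual of $H_1^\sigma$.

By (1), each element of $\widehat H^\sigma$ is uniquely $\re[(\alpha,\phi^\sigma\alpha)]+r$ with $\alpha$ holomorphic and $r\in\ker p$. Thus, for the norm of Lemma \ref{integrable}, $\|\ell\|$ and $1+\|\psi\|$ agree up to a bounded factor. As $\ell$ is flat, Lemmas \ref{integrable} and \ref{liouville} show that $\psi$ is a flat section of $V_\C$. By irreducibility $\psi=0$. This holds for every $\ell$, which proves (2).
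\end{proof}

\begin{cor}\label{same-spec}
The variations of Hodge structure $W_1$ and $W_2$ are isomorphic on $\Delta$, and $\Spec(X_1)=\Spec(X_2)$ for all $(X_1,X_2)\in\Delta$.
\end{cor}

\begin{proof}
The isomorphism is $\bigoplus_\sigma\phi^\sigma$. On each summand it multiplies the Hodge norm by a constant, and it takes $\omega_1$ to $\omega_2$. Now apply \eqref{rauch} to the Teichm\"uller disk of the pair.
\end{proof}

\begin{proof}[Proof of Theorem \ref{algebraic}]
By Theorem \ref{wand} it suffices to show that a linear correspondence $\Delta$ is algebraic. It is then prime, because its two areas are equal.

By Theorem \ref{structure}, there is an abelian scheme $A_i$ over $\cM_i$, a quotient of the Jacobian, with $H^1(A_i;\R)=W_i$. The field $k$ acts on $A_i$ up to isogeny, with eigenspaces $H_i^\sigma$. Fix $x\in\Delta$. The map $\bigoplus_\sigma\phi^\sigma$ is rational and respects Hodge structures. So for some integer $m\ge1$, its $m$-th multiple is induced near $x$ by an isogeny $f:A_2\to A_1$, and $f^*\omega_1=m\omega_2$.

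By Lemma \ref{graph}, $T\Delta$ is defined by finitely many equations
\begin{equation}\label{equations}
\sum_jc_j\int_{\gamma_j}\omega_1+\sum_jc'_j\int_{\gamma'_j}\omega_2=0,\qquad c_j,c'_j\in k,
\end{equation}
where $\gamma_j,\gamma_j'$ are integral relative cycles. Clearing denominators, we may assume that $c_j$ and $c_j'$ act by endomorphisms. Integration over $\gamma_j$ defines a vector $u_j\in\Lie A_1$. Its image $a_j\in A_1$ is the Abel--Jacobi image of $\partial\gamma_j$, which is an algebraic section over $\cM_1$. Define $u'_j$ and $a'_j$ in the same way.

On $\Delta$ near $x$ we have
\begin{equation}\label{lie}
m\sum_jc_ju_j+f_*\sum_jc'_ju'_j=0 .
\end{equation}
Indeed, pairing the left side with a holomorphic form $\alpha$ in $H_1^\sigma\otimes\C$ gives $m$ times the conjugate of \eqref{equations} by $\sigma$, evaluated on $(\alpha,\phi^\sigma\alpha)$. This is zero by Proposition \ref{hodge}(2). Hence
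\begin{equation}\label{torsion}
m\sum_jc_ja_j+f\Bigl(\sum_jc'_ja'_j\Bigr)=0\quad\text{in }A_1.
\end{equation}

Homomorphisms $A_2\to A_1$ are parametrized by a disjoint union of schemes that are finite and unramified over $\cM_1\times\cM_2$. In the component containing $f$, let $Z$ be the algebraic set defined by $f^*\omega_1=m\omega_2$ and the relations \eqref{torsion}. Near $(x,f)$ it contains $\Delta$.

Conversely, at a point of $Z$ near $(x,f)$, the left side of \eqref{lie} is a small lattice vector, so it is zero. Pairing it with $\omega_1$ gives \eqref{equations}. Thus the germs of $Z$ and $\Delta$ coincide.

The image of $\Delta$ in $\cM_1\times\cM_2$ is a closed irreducible analytic set. It has an open subset in common with an irreducible component of the image of $Z$, so it equals that component. Hence it is algebraic.
\end{proof}

\section{Proof of Main Theorem}

From now on we do not distinguish linear correspondences from prime subvarieties. We begin with finiteness.

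\begin{proof}[Proof of Theorem \ref{finite}]
Let $Y$ be the closure of the union of the sets $\Delta^1$, over all nontoral prime subvarieties $\Delta$. By Theorem \ref{wand}, $Y$ is a finite union of pieces, each of which is a product $\cN_1^1\times\cN_2^1$ or the unit area locus of a prime subvariety. Choose this union with no redundant piece. Each $\Delta^1$ has a dense orbit, so it lies in a single piece. A prime subvariety containing a nontoral one is nontoral. It therefore suffices to show that no piece is a product.

Suppose $\cN_1^1\times\cN_2^1$ is a piece. Let $O$ be the set of its points $(X_1,X_2)$ such that:
\begin{enumerate}
\item at each $X_i$, the form $B$ has the largest rank that it attains on $\cN_i$;
\item the forms $B$ at $X_1$ and $X_2$ have no common singular value in $(0,1)$.
\end{enumerate}
The first condition is open and dense by analyticity. Where it holds, the number of nonzero singular values is locally constant, and $s_2<1$, so the second condition is open. For each fixed $X_2$, Lemma \ref{no-constant} shows that the second condition holds for an open dense set of $X_1$. So $O$ is open and dense in the piece.

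Since the piece is not redundant, some point of $O$ lies in no other piece. By the definition of $Y$, there is then a nontoral prime subvariety $\Delta\subset\cN_1\times\cN_2$ that meets $O$. On the nonempty open set $\Delta^1\cap O$, the list $\Spec(X_1)=\Spec(X_2)$ of Corollary \ref{same-spec} has no entry in $(0,1)$. So it vanishes there. The projections of $\Delta$ are submersions, and this contradicts Lemma \ref{nonconstant}.
\end{proof}

Now let $\cM_1,\cM_2$ be nontoral. Let $E(\cM_1,\cM_2)$ be the union of all quasidiagonals in $\cM_1\times\cM_2$. Let $S(\cM_1,\cM_2)$ be the set of pairs $(X_1,X_2)$ of equal area such that
\[
\Spec(gX_1)=\Spec(gX_2)\qquad\text{for all }g\in G.
\]
By Corollary \ref{same-spec}, $E\subset S$.

\begin{defn}
A \define{patch} in $\cM_1\times\cM_2$ is a connected open subset of a linear subspace defined over $\R$, in a period chart, on which both projections are submersions.
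\end{defn}

\begin{lemma}\label{criterion}
The set $E(\cM_1,\cM_2)$ is a finite union of quasidiagonals, possibly empty. Every patch contained in $S(\cM_1,\cM_2)$ is contained in one of them.
\end{lemma}

\begin{proof}
The unit area locus of $S$ is closed and $G$-invariant, and so is its image in the product of strata. Decompose this image into finitely many pieces by Theorem \ref{wand}. Call a piece dominant if its projections are dense in $\cM_1^1$ and $\cM_2^1$.

The normalization maps are generically injective and $S$ is closed, so each dominant piece lifts to a subset of $S$. By Lemma \ref{nonconstant}, no such piece is the full product. So each dominant piece is the unit area locus of a quasidiagonal.

Let $L\subset S$ be a patch. After normalizing area, the pieces that are not dominant meet $L$ in a nowhere dense set, because the projections of $L$ are open. So one of these quasidiagonals contains a nonempty open subset of $L$. Being a closed analytic set, it contains $L$.

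Every quasidiagonal contains a patch as an open subset, and so it is contained in one of the finitely many just found.
\end{proof}

The irreducible components of $E$ are thus the maximal quasidiagonals.

\begin{lemma}\label{branches}
Let $\Delta$ be a maximal quasidiagonal in $\cM_1\times\cM_2$. Then each $T\Delta$ is the preimage of the graph of a linear isomorphism
\[
T\cM_1/R_0(\cM_1)\longrightarrow T\cM_2/R_0(\cM_2).
\]
\end{lemma}

\begin{proof}
Let $N_i=T\Delta\cap T\cM_i$. Since $T\Delta$ surjects onto both factors, it is the preimage of the graph of an isomorphism $T\cM_1/N_1\to T\cM_2/N_2$. We must show that $N_i=R_0(\cM_i)$.

By Lemma \ref{graph}, $N_i\subset\ker p$. Moving along $N_2$ fixes $X_1$, so by Corollary \ref{same-spec} it fixes the Hodge structure on $W_2$. This holds on an open subset of $\cM_2$, and hence everywhere by analyticity. So $N_2\subset R_0(\cM_2)$, and likewise for $N_1$.

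For the converse, let $X\in\cM_i$ and let $v\in R_0(\cM_i)\otimes\C$ be small. Every $g\in G$ carries the segment from $X$ to $X+v$ to a segment tangent to $R_0\otimes\C$. So the Hodge structure on $W_i$ is the same at $gX$ and at $g(X+v)$. By \eqref{rauch}, $\Spec(gX)=\Spec(g(X+v))$ for all $g$. Rel also preserves area.

It follows that if $L$ is a small patch that is open in $\Delta$, then
\[
L'=\{(X_1+v_1,X_2+v_2):(X_1,X_2)\in L,\ v_i\in R_0(\cM_i)\otimes\C\text{ small}\}
\]
is a patch contained in $S$. By Lemma \ref{criterion} it lies in a quasidiagonal. That quasidiagonal contains $L$, so it contains $\Delta$, and by maximality it equals $\Delta$. Hence $R_0(\cM_i)\subset N_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
On the disjoint union of all $\cM\in\cR$, write $X_1\approx X_2$ if $(X_1,X_2)\in E(\cM_1,\cM_2)$. This relation is reflexive and symmetric.

Suppose $X_1\approx X_2$ and $X_2\approx X_3$. Choose branches of maximal quasidiagonals through $(X_1,X_2)$ and $(X_2,X_3)$. By Lemma \ref{branches}, their composition contains a patch through $(X_1,X_3)$, given by the composition of the two linear isomorphisms. This patch lies in $S(\cM_1,\cM_3)$. By Lemma \ref{criterion} it lies in a maximal quasidiagonal, and by comparing dimensions it is open in a branch of that quasidiagonal. So $\approx$ is transitive, and compositions of branches are branches.

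Let $\cM_\cR$ be the quotient space and let $\pi_\cM$ be the quotient maps. The relation is $\GL^+(2,\R)$-invariant, so the action descends. The projections of quasidiagonals are open, so each $\pi_\cM$ is open. Each $E(\cM_1,\cM_2)$ is closed, so $\cM_\cR$ is Hausdorff. The projections of quasidiagonals are dense, so each $\pi_\cM$ has dense image. In particular $\cM_\cR$ is connected.

Let $X\in\cM$. Near $(X,X)$, the set $E(\cM,\cM)$ is the union of its finitely many branches through that point. By the first part of the proof, they form a finite group $\Gamma_X$ of linear automorphisms of $T\cM/R_0$, and this group fixes the class of $\omega$. So a neighborhood of $\pi_\cM(X)$ is the quotient by $\Gamma_X$ of a neighborhood of that class in $(T\cM/R_0)\otimes\C$. The transition maps between these charts are given by branches of the sets $E$, so they are real linear. This defines the orbifold structure and the period charts.

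\medskip
\noindent\underline{Part (1).} The description of $\pi_\cM$ in charts holds by construction. A nonempty fiber has the form $\{X':(X,X')\in E(\cM,\cM)\}$, so it is a closed algebraic set. By Lemma \ref{branches}, it is locally a single plaque of the foliation by $R_0$. So it is smooth, and its finitely many connected components are leaves. Every leaf occurs in this way.

\medskip
\noindent\underline{Part (2).} The fiber product is $E(\cM_1,\cM_2)$ by construction. Apply Lemma \ref{criterion}.

\medskip
\noindent\underline{Part (3).} Write $\mu=\mu_\cM$. The measure $(\pi_\cM)_*\mu$ does not depend on $\cM$, since the measure of a quasidiagonal is a joining carried by the fiber product.

Let $\lambda$ be any $P$-invariant self-joining of $\mu$. The measure $\mu$ is ergodic for $P$, so almost every ergodic component of $\lambda$ has both marginals equal to $\mu$. By Theorems \ref{wand} and \ref{algebraic}, each such component is either $\mu\times\mu$ or the measure of a quasidiagonal in $\cM\times\cM$. Hence
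\begin{equation}\label{decomposition}
\lambda=t\,(\mu\times\mu)+(1-t)\lambda',\qquad 0\le t\le1,
\end{equation}
where $\lambda'$ is a joining carried by $\{\pi_\cM(X)=\pi_\cM(X')\}$.

Let $\mathcal F$ be a nontrivial $P$-invariant sub-$\sigma$-algebra, and take $\lambda$ to be the relatively independent self-joining over $\mathcal F$. If $F\in\mathcal F$ and $0<\mu(F)<1$, then $\lambda(F\times F^c)=0$. So $t=0$. Thus two conditionally independent points have the same image under $\pi_\cM$ almost surely. This means that $\pi_\cM$ is $\mathcal F$-measurable.

Finally, any $P$-invariant self-joining of $\cM_\cR$ lifts to one of $\cM$, by taking the relatively independent extension. By \eqref{decomposition}, it is a convex combination of the product and the diagonal. If it is ergodic for $P$ or for $G$, it is one of the two.
\end{proof}

\section{Appendix}

Here we prove the estimate used in Proposition \ref{hodge}. Each class $c\in H^1(X,\Sigma;\R)$ is uniquely $[\re\alpha]+r$, with $\alpha$ holomorphic and $r\in\ker p$. Put
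\[
\|c\|=\|\alpha\|+|r|,
\]
where $\|\alpha\|$ is the Hodge norm and $|\cdot|$ is a fixed norm on the trivial local system $\ker p$. The induced norm on absolute cohomology is the Hodge norm. For a unit area surface $X$, let $\epsilon(X)$ be the minimum of $1/2$ and the length of its shortest saddle connection.

\begin{lemma}\label{integrable}
Fix a stratum and a compact set $K\subset G$. There are constants $C,N$ such that, for $g\in K$, parallel transport from $X$ to $gX$ and its inverse have norm at most $C\epsilon(X)^{-N}$. The function $\log\epsilon$ is integrable for every affine measure.

Consequently, let $\xi$ be a nonzero flat section, over a linear correspondence, of a local system built from the cohomology of the two components by taking subquotients, sums, duals and tensor products. Then $\sup_{g\in K}\bigl|\log\|\xi(gx)\|-\log\|\xi(x)\|\bigr|$ is integrable.
\end{lemma}

\begin{proof}
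Write $\epsilon=\epsilon(X)$. Every point of $X$ is within $C/\epsilon$ of $\Sigma$, so the triangles of a Delaunay triangulation $\cT$ have circumradius at most $C/\epsilon$ \cite{MasurSmillie}. Hence the edges have length between $\epsilon$ and $C/\epsilon$, and the sines of the angles are at least $\epsilon^2/C$. The triangulation $g\cT$ of $gX$ satisfies the same bounds with a different constant.

Let $|c|_\cT$ be the largest absolute value of $c$ on an edge. This norm is preserved by parallel transport. So it suffices to show that $\|c\|$ and $|c|_\cT$ agree up to a factor $C\epsilon^{-N}$, for any triangulation with these bounds.

The closed form that represents $c$ and is constant on each triangle has $L^2$ norm at most $C\epsilon^{-1}|c|_\cT$. Harmonic forms minimize the $L^2$ norm, so $\|\alpha\|\le C\epsilon^{-1}|c|_\cT$.

Each edge is a union of $O(\epsilon^{-2})$ segments, each lying well inside an embedded disk of flat radius comparable to $\epsilon$. These disks are either Euclidean or centered at a point of $\Sigma$. By the Cauchy estimates, the integral of $\alpha$ over each segment is at most $C\|\alpha\|$ in absolute value. So $|[\re\alpha]|_\cT\le C\epsilon^{-2}\|\alpha\|$.

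Finally, $r$ is a function on $\Sigma$ modulo constants, and the edges form a connected graph. So $|r|_\cT$ and $|r|$ agree up to a bounded factor. These three estimates give the comparison in both directions.

By the Siegel--Veech formula \cite{Veech,EskinMasur}, the set $\{\epsilon<\delta\}$ has measure $O(\delta^2)$ for each affine measure. So $\log\epsilon$ is integrable. The last assertion follows because the marginals of $\nu_\Delta$ are affine.
\end{proof}

\end{document}
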